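\documentclass[twoside,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\Fp{{\mathbb F}_p}
\def\O{{\mathscr O}}
\def\A{{\mathscr A}}
\def\Sg{\varSigma}
\def\Lm{\varLambda}
\def\GL{\operatorname{GL}}
\def\SU{\operatorname{SU}}
\def\Mat{\operatorname{Mat}}
\def\Ker{\operatorname{Ker}}
\def\CH{\operatorname{CH}}
\def\diag{\operatorname{diag}}
\def\ord{\operatorname{ord}}
\def\ssm{\smallsetminus}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\secref#1{\S\ref{#1}}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\begin{document}

\title[Local Riemann--Hilbert problem]{On the local Riemann--Hilbert problem\\ in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

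\begin{abstract}
We study when a germ of a flat meromorphic connection in $n$ variables can be written as a linear Pfaffian system without introducing new poles. Such a connection is known to be a stably free module, and the question is whether it is free.

We prove that all connections of rank $r$ are free if and only if $r=1$ or $r\ge n-1$. The same condition is necessary and sufficient for every $r$-dimensional local monodromy to be realized by a regular system without apparent singularities. Thus both statements hold in three variables and fail in four. The counterexamples have finite irreducible monodromy. The failure can be repaired by adding trivial equations, but their number is unbounded already in rank two.
\end{abstract}

\maketitle

\section{Linear systems in one and several variables}

\subsection{Systems and connections}
Near a singular point, a linear ordinary differential equation can be given as a scalar equation, as a first order system, or as a vector space with a derivation over the field of meromorphic germs. Weyl equivalence of scalar equations and meromorphic gauge equivalence of systems both mean isomorphism of these spaces. The local theory of Tanny and Yakovenko \cite{TY} moves freely between equations and systems, and its first remark points to the multidimensional generalization. In several variables the dictionary meets a difficulty at the first step: the coefficients form a ring, and a module over it need not have a basis.

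Let $\O$ be the ring of holomorphic germs on $(\C^n,0)$, let $f\in\O$ be a nonzero germ with $f(0)=0$, and put
\[
\Sg=\{f=0\},\qquad \A=\O[1/f].
\]
The hypersurface $\Sg$ may be arbitrarily singular. A \emph{Pfaffian system} of size $r$ with poles on $\Sg$ is a matrix equation
\begin{equation}\label{ps}
dX=\Omega X,\qquad d\Omega=\Omega\wedge\Omega,
\end{equation}
where $\Omega$ is an $(r\times r)$-matrix of 1-forms with coefficients in $\A$. The group $\GL(r,\A)$ acts on such systems by gauge transformations; see \cite{NY}.

\begin{Def}
A \emph{connection} with poles on $\Sg$ is a finitely generated $\A$-module $M$ with commuting $\C$-linear operators $\nabla_1,\dots,\nabla_n$ such that $\nabla_i(am)=(\partial_ia)m+a\nabla_im$ for $a\in\A$, $m\in M$. Its \emph{rank} is its dimension over the field of fractions of $\A$. We say that $M$ \emph{has a Pfaffian form} if it is a free $\A$-module.
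\end{Def}

In a basis of $M$ the equation of horizontal sections is a system \eqref{ps}, and a change of basis is a gauge transformation. A basis always exists over the field of all meromorphic germs, but the resulting system may have poles outside $\Sg$. These are the \emph{apparent singularities}.

\subsection{The local Riemann--Hilbert problem}\label{sec:rh}
Let $B$ be a small ball centered at the origin. Continuation of the solutions of \eqref{ps} defines the monodromy representation
\begin{equation}\label{rho}
\rho\colon\pi_1(B\ssm\Sg)\to\GL(r,\C).
\end{equation}
A system, or a connection, is \emph{regular} if its solutions grow moderately near $\Sg$. The \emph{local Riemann--Hilbert problem} asks for a regular system \eqref{ps}, with poles only on $\Sg$, having a prescribed monodromy \eqref{rho}.

By Deligne's theorem \cite{Del}, taking the monodromy is an equivalence between the category of regular connections with poles on $\Sg$ and the category of finite-dimensional representations of $\pi_1(B\ssm\Sg)$. Hence the problem is solvable for $\rho$ exactly when the corresponding regular connection has a Pfaffian form.

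\subsection{Known cases}
If $\Sg$ has normal crossings, in particular if $n=1$, the local Riemann--Hilbert problem is solved by an Euler system $\Omega=\sum A_j\,dx_j/x_j$ with commuting constant matrices \cite{Del,NY}. For $n=2$ every connection has a Pfaffian form, because reflexive modules over $\O$ are free; see Kita \cite{Kita} for the Riemann--Hilbert problem and Sabbah \cite{Sab} for irregular connections. This argument is not available for $n\ge3$. Malgrange \cite{Mal96,Mal04} proved that in any dimension a connection is \emph{stably} free: it has a Pfaffian form after sufficiently many trivial equations $du=0$ are added. To our knowledge it has remained open whether they are ever needed.

The underlying algebraic question has been studied mostly for a smooth divisor, where it is Quillen's question on projective modules over $\O[1/f]$; see \cite{BR,Pop,Swan}. On affine varieties, the closest results are the cancellation theorems of Suslin \cite{Sus77,Sus82} and Fasel, Rao and Swan \cite{FRS}, and the non-free stably free modules of Mohan Kumar \cite{MK}. These works do not involve connections. Flatness is an overdetermined condition, so a non-free module does not by itself give a non-free connection.

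\subsection{Goals of the paper and main results}
We settle the question for all dimensions and ranks.

\begin{Thm}\label{thm:main}
For positive integers $n,r$ the following conditions are equivalent.
\begin{enumerate}
\item Every connection of rank $r$ on $(\C^n,0)$, regular or not and with poles on any hypersurface, has a Pfaffian form.
\item The local Riemann--Hilbert problem on $(\C^n,0)$ is solvable for every hypersurface and every representation of dimension $r$.
\item $r=1$ or $r\ge n-1$.
\end{enumerate}
If $2\le r\le n-2$, then \textup{(2)} fails for an algebraic hypersurface and an irreducible representation with finite image.
\end{Thm}

The cases are listed in Table~1. The same range of $(n,r)$ answers the global problem in $\C^n$ (Corollary~\ref{cor:global}). The second theorem shows that a counterexample can be far from free.

\begin{Thm}\label{thm:stab}
A connection of rank $r\le n-1$ on $(\C^n,0)$ has a Pfaffian form after $n-1-r$ trivial equations are added. For every prime $p$ there is a regular connection of rank $2$ with finite monodromy on $(\C^{2p+2},0)$ which has no Pfaffian form after $p-2$ trivial equations are added.
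\end{Thm}

\begin{table}[ht]
\caption{Existence of a Pfaffian form in $n$ variables.}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Rank & Pfaffian form & Proof\\ \hline
$r=1$ or $r\ge n$ & always exists & classical, see \secref{sec:modules}\\ \hline
$r=n-1\ge2$ & always exists & \secref{sec:exist}\\ \hline
$2\le r\le n-2$ & may not exist & \secref{sec:counter}\\ \hline
\end{tabular}
\end{table}

To prove existence we encode a module by a finite collection of curves with additional data, and then push the curves into $\Sg$, where they disappear. The encoding is a variant of the technique of Euler class groups \cite{BS}. The step that changes the degrees of the curves follows the usual construction of norms in Milnor $K$-theory \cite{BT}.

The counterexamples use Mohan Kumar's idea \cite{MK} of removing a hypersurface all of whose points have degree divisible by a given number, and an integrality condition of Schwarzenberger type \cite{Hir}. The new point is that a flat connection can be constructed with poles on such a hypersurface only. Theorem~\ref{thm:stab} uses Steenrod operations, as in \cite{BoS,Ray}.

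\section{Modules of meromorphic sections}\label{sec:modules}

All modules below are finitely generated. The ring $\A$ is a regular domain of dimension $n-1$.

\subsection{Stable freeness}
We recall the proof of Malgrange's result.

\begin{Prop}\label{prop:stably}
Every connection is a projective $\A$-module, and every projective $\A$-module is stably free.
\end{Prop}

\begin{proof}
Let $Q$ be a presentation matrix of $M$. Lifting $\nabla_i$ to the generators gives $\partial_iQ=B_iQ+QC_i$ for some matrices $B_i,C_i$. Hence the ideals of minors of $Q$ are stable under all $\partial_i$. A nonzero stable ideal contains a nonzero power series with all its derivatives, so it is the unit ideal. Thus each Fitting ideal of $M$ is $0$ or $\A$, and $M$ is projective.

Any $\A$-module is a localization of an $\O$-module, and so has a finite free resolution. For a projective module this resolution splits.
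\end{proof}

In particular, a projective module of rank one is free: it is its own determinant.

\subsection{Unimodular rows and first results}
A row $v=(v_0,\dots,v_d)$ over a ring is \emph{unimodular} if its entries generate the unit ideal. Its kernel $\Ker v=\{\xi:\sum v_i\xi_i=0\}$ is then projective of rank $d$. If $P\oplus\A^k$ is free and $k\ge1$, then $P\oplus\A^{k-1}$ is the kernel of a unimodular row. By descending induction on $k$, it is enough to study such kernels.

\begin{Lem}\label{lem:sard}
Let $v=(v_0,\dots,v_d)$ be unimodular over $\A$. After a constant invertible linear change of its entries, the ideal $J=(v_1,\dots,v_d)$ has the following properties. If $d\ge n$, then $J=\A$. If $d=n-1$, then $J$ is the intersection of a finite, possibly empty, set of maximal ideals of height $d$.
\end{Lem}

\begin{proof}
Multiplying by a power of $f$, we may assume that the $v_i$ are holomorphic in $B$ and have no common zeros outside $\Sg$. By Sard's theorem the map $[v]\colon B\ssm\Sg\to\P^d$ has a regular value, which we move to $(1:0:\cdots:0)$. Then $dv_1,\dots,dv_d$ are independent at every common zero of $v_1,\dots,v_d$ outside $\Sg$.

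By the analytic Nullstellensatz, $J$ and the $(d\times d)$-minors of the Jacobian matrix generate the unit ideal of $\A$. So for each prime $\mathfrak p\supseteq J$ the elements $v_1,\dots,v_d$ are independent in $\mathfrak p\A_{\mathfrak p}/\mathfrak p^2\A_{\mathfrak p}$. They are therefore part of a regular system of parameters of $\A_{\mathfrak p}$. Since $\dim\A=n-1$, both claims follow.
\end{proof}

If $J=\A$, then $\Ker v$ is free. Thus all projective modules of rank $\ge n$ are free. Together with the case of rank one, this covers $n\le2$.

\section{Existence of Pfaffian forms}\label{sec:exist}

In this section we gain one more unit of rank. Flatness plays no role here.

\begin{Thm}\label{thm:free}
Every projective $\A$-module of rank $\ge n-1$ is free.
\end{Thm}

By \secref{sec:modules}, it remains to treat the kernel of a unimodular row $(v_0,\dots,v_d)$ with
\[
d=n-1\ge2.
\]
We use the theorem of Lindel and Popescu \cite{Lin,Pop}: \emph{if a regular Noetherian ring $S$ contains a field, then every projective $S[T]$-module is extended from $S$}. Consequently, the values at $T=0$ and $T=1$ of a unimodular row over $\A[T]$ have isomorphic kernels.

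\subsection{Framed ideals}
\begin{Def}
A \emph{framed ideal} of a Noetherian ring $S$ is a triple $\alpha=(J,\omega,g)$, where $J\subseteq S$ is an ideal, $\omega=(\omega_1,\dots,\omega_d)$ generates $J/J^2$, and $g$ is a unit of $S/J$.
\end{Def}

Choose representatives $w_1,\dots,w_d\in J$ of $\omega$. The image of $J$ in $S/(w_1,\dots,w_d)$ equals its own square, so it is generated by a unique idempotent. This gives a canonical decomposition
\[
S/(w_1,\dots,w_d)=S/J\times S'.
\]
Choose $w_0\in S$ with the components $(g,1)$. The row $w=(w_0,\dots,w_d)$ is unimodular, and we call it a \emph{lift} of $\alpha$. Every unimodular row $v$ is a lift of the framed ideal with $J=(v_1,\dots,v_d)$, $\omega_i=v_i$ and $g=v_0$.

\begin{Lem}\label{lem:framed}
All lifts of a framed ideal $\alpha$ of $\A$ have isomorphic kernels. Their isomorphism class $P(\alpha)$ has the following properties.
\begin{enumerate}
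\item If $\alpha(T)$ is a framed ideal of $\A[T]$, then $P(\alpha(0))=P(\alpha(1))$.
\item If $\A/J=\A/J_1\times\A/J_2$ and $g=(g_1,1)$, then $P(J,\omega,g)=P(J_1,\omega,g_1)$.
\item If $J=\A$, then $P(\alpha)$ is free.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $w,w'$ be two lifts. The elements $(1-T)w_i+Tw_i'$, $1\le i\le d$, represent $\omega$ over $\A[T]$. Complete them to a lift $w(T)$ of the constant framed ideal. The rows $w(0)$ and $w$ differ only in the zeroth entry, by a combination of the other entries, and the same holds for $w(1)$ and $w'$. Hence $\Ker w\simeq\Ker w(0)\simeq\Ker w(1)\simeq\Ker w'$.

A lift of $\alpha(T)$ specializes to lifts of $\alpha(0)$ and $\alpha(1)$, which proves (1). In (2), a lift of the first triple is also a lift of the second. In (3), the row $(1,0,\dots,0)$ is a lift.
\end{proof}

\subsection{Configurations}
Denote the coordinates by $s,x_1,\dots,x_d$, and put
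\[
K=\C\{s\}[1/s],\qquad R=\C\{s\}[x_1,\dots,x_d]\subset\O.
\]
Framed ideals are easier to deform over the polynomial ring $K[x]$, so we need a way to carry them back to $\A$.

Call an ideal $I\subseteq K[x,T]$ \emph{small} if for each $i$ it contains an element of $R[T]$ congruent modulo $s$ to a power of $x_i$. For such an ideal put
\[
I^\sharp=(I\cap R[T])\,\A[T].
\]
The ideal $I^\sharp+(s)$ contains a power of the maximal ideal of $\O$, hence a power of $f$. Thus \emph{$s$ is invertible modulo $I^\sharp$}. There are therefore natural maps $K[x,T]/I\to\A[T]/I^\sharp$ and $I/I^2\to I^\sharp/(I^\sharp)^2$, and the image of the second one generates the target. So a framed ideal $(I,\omega,g)$ induces a framed ideal of $\A[T]$.

The same definitions apply without the variable $T$. The construction commutes with the substitutions $T=0,1$, because an ideal modulo which $s$ is invertible is determined by its localization at $s$.

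Let $\Lm$ be a finite product of finite extensions of $K$. By the Puiseux theorem each factor has the form $\C\{\tau\}[1/\tau]$, where $s$ is a power of $\tau$. Let $\Lm^+\subset\Lm$ be the set of elements of positive order in every factor. If a tuple $\xi\in(\Lm^+)^d$ generates the $K$-algebra $\Lm$, denote by $I_\xi$ the kernel of the map $K[x]\to\Lm$, $x\mapsto\xi$. This ideal is small, since it contains the characteristic polynomial of each $\xi_i$. The $\Lm$-module $I_\xi/I_\xi^2$ is free of rank $d$.

\begin{Def}
A \emph{configuration} is a collection $(\Lm,\xi,\omega,g)$, where $\xi\in(\Lm^+)^d$ generates $\Lm$, $\omega$ is a basis of $I_\xi/I_\xi^2$, and $g$ is a unit of $\Lm$. We write $P(\Lm,\xi,\omega,g)$ for the module associated with the induced framed ideal of $\A$.
\end{Def}

\begin{Lem}\label{lem:weier}
Let $\mathfrak a\subset\O$ be the ideal of a reduced curve germ with no branch in $\{s=0\}$. Then $\Lm=(\O/\mathfrak a)[1/s]$ is a finite product of finite extensions of $K$, the image $\xi$ of $x$ lies in $(\Lm^+)^d$ and generates $\Lm$, and $\mathfrak a\cap R=I_\xi\cap R$ generates $\mathfrak a$.
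\end{Lem}

\begin{proof}
By the Weierstrass preparation theorem, $\O/\mathfrak a^2$ is a finite $\C\{s\}$-module generated by monomials in $x$. So $R\to\O/\mathfrak a^2$ is onto, which gives the claims on $\Lm$ and $\xi$. It also shows that $\mathfrak a\cap R$ generates $\mathfrak a$ modulo $\mathfrak a^2$, and Nakayama's lemma finishes the proof.
\end{proof}

\subsection{Moving a configuration}
The next lemma is where we need $d\ge2$.

\begin{Lem}\label{lem:move}
Let $(\Lm,\xi,\omega,g)$ be a configuration and let $\eta\in(\Lm^+)^d$.
\begin{enumerate}
\item If $\eta$ generates $\Lm$, then $P(\Lm,\xi,\omega,g)=P(\Lm,\eta,\omega',g)$ for some $\omega'$.
\item If $f(s,\eta)=0$ in $\Lm$, then $P(\Lm,\xi,\omega,g)$ is free.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $a,b$ run over the $K$-homomorphisms $\Lm\to\overline K$. A tuple $\zeta$ generates $\Lm$ if and only if the points $\zeta^a\in\overline K{}^d$ are pairwise distinct. Choose $\zeta\in(\Lm^+)^d$ so that
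\[
\zeta^a-\zeta^b\notin\overline K\,(\xi^a-\xi^b)\ \cup\ \overline K\,(\eta^a-\eta^b)\qquad\text{for all }a\ne b.
\]
Since $d\ge2$, these conditions exclude finitely many proper $K$-subspaces of $\Lm^d$. Any tuple outside them can be multiplied by a power of $s$ to bring it into $(\Lm^+)^d$.

For $\vartheta=\xi$ or $\vartheta=\eta$, let $I$ be the kernel of the map
\begin{equation}\label{segment}
K[x,T]\to\Lm[T],\qquad x\mapsto\vartheta(T)=(1-T)\zeta+T\vartheta.
\end{equation}
It is small, since it contains the characteristic polynomials of the $\vartheta_i(T)$ over $K[T]$. For $c\in\overline K$, $c\ne1$, the points $\vartheta(c)^a$ are pairwise distinct. The cokernel of \eqref{segment} is a finite $K[T]$-module whose fibers at such $c$ vanish. So \eqref{segment} is onto after inverting $1-T$, and it is onto without localization if $\vartheta$ generates $\Lm$.

Suppose that $\vartheta$ generates $\Lm$. Then $I/I^2$ is the conormal module of a closed embedding of smooth $K$-schemes. It is projective of rank $d$ over $\Lm[T]$, and hence free. Multiplying a basis by a matrix from $\GL(d,\Lm)$, we can prescribe its value at either end of the segment. Taking the constant unit $g$ and applying Lemma~\ref{lem:framed}(1), we pass from $\xi$ to $\zeta$ and, in case (1), from $\zeta$ to $\eta$.

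In case (2) take $\vartheta=\eta$. The same argument extends the configuration at $\zeta$ to a framed ideal over $K[x,T,(1-T)^{-1}]$. We claim that $1-T$ is invertible modulo $I^\sharp$. Granting this, we obtain a framed ideal of $\A[T]$ whose value at $T=1$ is the unit ideal, and the module is free by Lemma~\ref{lem:framed}(1),(3).

To prove the claim, let $\mathfrak b$ be the kernel of the substitution $\O\to\Lm$, $x\mapsto\eta$. It contains $f$, and by Lemma~\ref{lem:weier} it is generated by $\mathfrak b\cap R$. Let $h\in\mathfrak b\cap R$. Then $h(s,\eta(T))$ is divisible by $1-T$, and its coefficients are integral over $\C\{s\}$. Substituting $h$ into the characteristic polynomial of this element over $K[T]$, we get an element of $I\cap R[T]$ congruent modulo $1-T$ to a power of $h$. Hence the radical of $I^\sharp+(1-T)$ contains $\mathfrak b$, and so contains the unit $f$.
\end{proof}

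\subsection{Increasing the ramification}
A branch in $\Sg$ may be more ramified over the $s$-axis than the given configuration. In that case we first have to enlarge $\Lm$.

\begin{Lem}\label{lem:ramify}
Let $e\ge2$. Any configuration can be replaced, without changing its module, by a configuration whose algebra contains an $e$-th root of $s$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:framed}(2) we may discard the factors of $\Lm$ in which $g=1$. Then $g-1$ is invertible.

Let $\Lm'$ be obtained from $\Lm$ by adjoining to each factor $\C\{\tau\}[1/\tau]$ a root $\sigma=\tau^{1/e}$. It contains an $e$-th root of $s$. There is a generator $\gamma$ of $\Lm'$ over $\Lm$ whose norm is $g$. Indeed, in a factor where $g$ has order $j$, take $\gamma=c\,\sigma^j(1+\sigma)$ with a unit $c\in\C\{\tau\}$. Its $e$ conjugates are distinct. Its norm is $\pm c^e\tau^j(1\pm\tau)$, which equals $g$ for a suitable $c$.

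Let $p_1(z)\in\Lm[z]$ be the characteristic polynomial of $\gamma$, and put
\[
p_0(z)=(z-g)(z-1)^{e-1},\qquad p_T=(1-T)p_0+Tp_1,\qquad \mathscr C=\Lm[T,z]/(p_T).
\]
The polynomial $p_T$ is monic of degree $e$ with the constant term $(-1)^eg$. Therefore $z$ is a unit of $\mathscr C$.

Choose a generator $\theta\in\Lm^+$ of $\Lm$ over $K$, with minimal polynomial $\mu$. Choose $k$ so large that all non-leading coefficients of $q_T(u)=s^{ke}p_T(u/s^k)$ lie in $\Lm^+[T]$. Consider the surjection
\[
K[x,T]\to\mathscr C,\qquad x\mapsto(\theta,\,s^kz,\,0,\dots,0).
\]
Its kernel $I$ has $d$ generators: $\mu(x_1)$, a lift of $q_T(x_2)$ to $K[x_1,x_2,T]$, and $x_3,\dots,x_d$. It is small, because the norm of $q_T(x_2)$ from $\Lm[T,x_2]$ to $K[T,x_2]$ lies in $I$ and is congruent modulo $s$ to a power of $x_2$.

By Lemma~\ref{lem:move}(1) we may assume that $\xi=(\theta,s^kg,0,\dots,0)$. At $T=0$ we have
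\[
\mathscr C/(T)=\Lm\times\Lm[z]/(z-1)^{e-1},
\]
and the first factor is $K[x]/I_\xi$. The generators of $I$ give a basis of $I_\xi/I_\xi^2$. Multiplying them by a matrix from $\GL(d,\Lm)\subset\GL(d,\mathscr C)$, we obtain generators $\omega(T)$ of $I/I^2$ which give the basis $\omega$.

Consider the framed ideal $(I,\omega(T),z)$. At $T=1$ it is a configuration with the algebra $\Lm'$. At $T=0$ its unit is $(g,z)$, and $z-1$ is nilpotent in the second factor. Keeping the ideal and its generators fixed, we deform this unit to $(g,1)$ through the units $(g,1+T(z-1))$. We then discard the second factor by Lemma~\ref{lem:framed}(2), and the original configuration remains.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:free}}
Let $v$ and $J$ be as in Lemma~\ref{lem:sard}, with $d=n-1$ and $J\ne\A$. Then $\mathfrak a=J\cap\O$ is the ideal of a reduced curve with no branch in $\Sg$. Choose also an irreducible curve germ $C\subseteq\Sg$. Take linear coordinates in which none of these branches lies in $\{s=0\}$.

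By Lemma~\ref{lem:weier}, $\A/J=\Lm$ and $J=I_\xi^\sharp$. The surjection $I_\xi/I_\xi^2\to J/J^2$ is an isomorphism, since both modules are free of rank $d$ over $\Lm$. Thus $\Ker v$ is the module of a configuration.

Let $s=\tau^e$, $x=\psi(\tau)$ be a convergent parametrization of $C$, not necessarily injective, with $e\ge2$. By Lemma~\ref{lem:ramify} we may assume that $\Lm$ contains an element $\tau$ with $\tau^e=s$. Then $\eta=\psi(\tau)$ lies in $(\Lm^+)^d$ and satisfies $f(s,\eta)=0$. By Lemma~\ref{lem:move}(2) the module is free.\qed

\section{Connections without a Pfaffian form}\label{sec:counter}

\subsection{Connections defined by eigenvectors}
Let $f$ be a polynomial and $U=\{f\ne0\}\subset\C^n$. Let $W$ be an algebraic vector bundle of rank $r$ on $U$, and let $M$ be its module of sections, extended to $\A$.

\begin{Lem}\label{lem:eigen}
Suppose that $W$ carries an algebraic endomorphism $\Theta$ with $r$ distinct eigenvalues at each point, and an algebraic form $\Phi$ of degree $N\ge1$ on the fibers which vanishes on no eigenvector of $\Theta$. Then $M$ has a regular connection with finite monodromy. Its local horizontal frames consist of the eigenvectors normalized by $\Phi=1$.
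\end{Lem}

\begin{proof}
Near each point of $U$ the normalized eigenvectors form a holomorphic frame $\Xi$ with algebraic entries. It is unique up to a permutation and multiplication of its vectors by $N$-th roots of unity. Hence the formula $\nabla(\Xi u)=\Xi\,du$ defines a flat connection, whose monodromy lies in the finite group of such monomial matrices.

The covariant derivatives of an algebraic section of $W$ are algebraic, single-valued and holomorphic on $U$. They are therefore again algebraic sections of $W$, and $\nabla$ extends to $M$ by the Leibniz rule. The connection is regular because algebraic functions grow moderately.
\end{proof}

\subsection{The example}\label{sec:example}
Fix $r\ge2$ and put
\[
m=(r+1)!,\qquad N=m\cdot r!.
\]
On $\C^{r+2}$ with the coordinates $t,x_0,\dots,x_r$ introduce the monomials
\[
y_i=t^ix_i^N,\qquad z_i=t^ix_i^{N-1},\qquad Y=\sum y_i=x\cdot z.
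\]
Let $D=\diag(0,1,\dots,r)$. Where $tY\ne0$, define
\begin{equation}\label{data}
W=\{\xi\in\C^{r+1}:x\cdot\xi=0\},\qquad
\Theta\xi=D\xi-\frac{x\cdot D\xi}{Y}\,z,\qquad
\Phi(\xi)=\sum_{i=0}^r t^{-i}\xi_i^N.
\end{equation}
The operator $\Theta$ maps $W$ into itself. If all $x_i\ne0$, an eigenvector with the eigenvalue $\lambda$ is proportional to $\bigl(z_i/(\lambda-i)\bigr)_i$. So the eigenvalues are the roots of
\begin{equation}\label{elliptic}
\sum_{i=0}^r\frac{y_i}{\lambda-i}=0,
\end{equation}
which is the equation defining Jacobi's elliptic coordinates.

Call a point $(t,x)$ \emph{good} if $tY\ne0$ and the data \eqref{data} satisfy the assumptions of Lemma~\ref{lem:eigen} at this point. Let $e_0,\dots,e_r$ be the standard basis of $\C^{r+1}$.

\begin{Lem}\label{lem:phi}
There is a homogeneous polynomial $\varphi\in\C[y_0,\dots,y_r]$ of positive degree, with $\varphi(e_j)\ne0$ for all $j$, such that all points with $t\,\varphi(y)\ne0$ are good.
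\end{Lem}

\begin{proof}
First let $t=1$. Being good is a Zariski open condition on $[x]\in\P^r$. At $x=e_j$ we have $W=\{\xi_j=0\}$ and $\Theta=D|_W$. The eigenvectors are the $e_i$ with $i\ne j$, and $\Phi(e_i)=1$. So all vertices $[e_j]$ are good.

The image of the bad set under the map $[x_i]\mapsto[x_i^N]$ is closed and contains no vertex. Choose $\varphi$ vanishing on this image and at none of the vertices.

For any $t\ne0$ and any choice of $t^{1/N}$, the substitution $\tilde x_i=t^{i/N}x_i$, $\tilde\xi_i=t^{-i/N}\xi_i$ identifies the data \eqref{data} at $(t,x)$ with those at $(1,\tilde x)$. Since $\tilde x_i^N=y_i$, the lemma follows.
\end{proof}

We now fix the hypersurface and the module:
\begin{equation}\label{example}
f=t\cdot\varphi(x_0^N,\,tx_1^N,\dots,t^rx_r^N),\qquad M=\Ker(x_0,\dots,x_r)\subset\A^{r+1}.
\end{equation}
The row is unimodular because $f\in(x_0,\dots,x_r)$. By Lemma~\ref{lem:eigen}, $M$ is a regular connection of rank $r$ with finite monodromy. The polynomial $f$ is quasihomogeneous with the positive weights $N$ for $t$ and $r+1-i$ for $x_i$. So the local and the global fundamental groups of the complement coincide.

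\begin{Lem}\label{lem:irr}
The monodromy of $M$ is irreducible.
\end{Lem}

\begin{proof}
It is enough to use loops in $\{t=1\}$. After clearing denominators, \eqref{elliptic} becomes $\sum_i x_i^N\prod_{j\ne i}(\lambda-j)=0$. This is a diagonal form in at least three variables, and its coefficients have no common factor. Hence the polynomial is irreducible, and the monodromy permutes the eigenlines transitively.

The plane $x_2=\dots=x_r=0$ is not contained in $\Sg$. On this plane the eigenvectors are $e_2,\dots,e_r$ and $\xi=(x_1,-x_0,0,\dots,0)$. Since $N$ is even, $\Phi(\xi)=x_0^N+x_1^N$. A small loop around a linear factor of this binomial multiplies the normalized vector $\xi/\Phi(\xi)^{1/N}$ by a primitive $N$-th root of unity and fixes the other vectors of the frame.

By transitivity the monodromy group contains such a reflection for each eigenline. A nonzero invariant subspace therefore contains one eigenline, and then all of them.
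\end{proof}

\subsection{Degrees of points}
We now regard $t$ as a scalar. Put $k=\C((t))$ and
\[
F(x)=\varphi(x_0^N,\,tx_1^N,\dots,t^rx_r^N)\in k[x],\qquad S=\{F=0\}\subset\P^r_k.
\]

\begin{Lem}\label{lem:degree}
Every closed point of $S$ has degree over $k$ divisible by $m$. The same holds for the degree of every subvariety of $\P^r_k$ contained in $S$.
\end{Lem}

\begin{proof}
A point of degree $\delta$ has coordinates in $\C((t^{1/\delta}))$. Thus $\ord_ty_i\in i+(N/\delta)\Z$ whenever $x_i\ne0$. If the minimum of these orders were attained only at $y_j$, then the pure power of $y_j$, which occurs in $\varphi$, would have smaller order than all other terms. This is impossible on $S$. So $N$ divides $\delta(i-j)$ for some $i\ne j$. As $i-j$ divides $r!$, it follows that $m$ divides $\delta$.

The degree of a subvariety is the degree of a zero-cycle supported on it, which gives the second claim.
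\end{proof}

\subsection{The obstruction}
\begin{Prop}\label{prop:nonfree}
The module \eqref{example} is not free.
\end{Prop}

\begin{proof}
Suppose that it is. Since $\O\subset k[[x]]$, the kernel of the row $x$ is then also free over $k[[x]][1/F]$. We will build from its basis a vector bundle with impossible Chern classes. For the standard facts on Chow rings and $K$-groups we refer to \cite{Ful}.

\smallskip\noindent\emph{Step 1: a polynomial frame.}
Clearing denominators, write the basis as an $(r+1)\times r$ matrix $\Xi$ over $k[[x]]$. Its signed maximal minors are $gx_0,\dots,gx_r$ for some $g\in k[[x]]$. They generate the unit ideal after $F$ is inverted, so $g$ divides a power of $F$. Hence the initial form $g_0$ of $g$ also divides a power of $F$.

Each column of $\Xi$ is a combination of the Koszul relations $x_ie_j-x_je_i$. Truncating the coefficients at a high order does not change $g_0$. We may thus assume that $\Xi$ and $g$ are polynomial. Then $\Xi$ is a frame of the bundle $\{x\cdot\xi=0\}$ over the set $\{x\ne0,\ g\ne0\}\subset k^{r+1}$, and $\{g_0=0\}\subseteq S$.

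\smallskip\noindent\emph{Step 2: gluing.}
Let $V$ be the blow-up of $\P^{r+1}_k$ at the origin of this affine chart. It is a $\P^1$-bundle $\pi\colon V\to\P^r_k$ with two disjoint sections: the exceptional divisor $E\simeq\P^r_k$ and the hyperplane at infinity $L$. We regard $S$ as a subset of $E$. Let
\[
\mathscr F=\Ker\bigl(\mathcal O^{r+1}\xrightarrow{\ x\ }\mathcal O(1)\bigr)\quad\text{on }\P^r_k,
\]
and let $Z\subset V$ be the strict transform of the closure of $\{g=0\}$. Then $Z\cap E=\{g_0=0\}\subseteq S$.

Use the frame $\Xi$ to glue the trivial bundle on $V\ssm E$ to the bundle $\pi^*\mathscr F$ on $V\ssm(Z\cup L)$. We obtain a vector bundle of rank $r$ on $V\ssm S$, which is trivial on $L$ and equals $\mathscr F$ on $E\ssm S$. Extend it to a coherent sheaf on $V$, and let $\kappa\in K_0(V)$ be its class.

\smallskip\noindent\emph{Step 3: Chern classes.}
Put $\ell=[L]$ and $\varepsilon=-[E]$. Then $\ell\varepsilon=0$, and $\ell^j,\varepsilon^j$ form a basis of $\CH^j(V)$ for $1\le j\le r$. The degree identifies $\CH^{r+1}(V)$ with $\Z$, and $\ell^{r+1}=1$, $\varepsilon^{r+1}=-1$. On $L$ the class $\ell$ is the hyperplane class and $\varepsilon$ vanishes; on $E$ it is the other way around.

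For $1\le j\le r$, restriction to $L$ shows that $c_j(\kappa)$ is a multiple of $\varepsilon^j$. On $E\ssm S$ it agrees with $c_j(\mathscr F)=(-\varepsilon)^j$. The kernel of $\CH^j(E)\to\CH^j(E\ssm S)$ is generated by subvarieties of $S$. By Lemma~\ref{lem:degree},
\[
c_j(\kappa)\equiv(-\varepsilon)^j\pmod m,\qquad 1\le j\le r.
\]
The class $c_{r+1}(\kappa)$ vanishes on $V\ssm S$, where $\kappa$ is a bundle of rank $r$. It is therefore represented by a zero-cycle on $S$, and $c_{r+1}(\kappa)\equiv0\pmod m$.

For $\kappa'=\kappa+[\mathcal O(-E)]$ we get
\[
c(\kappa')\equiv\bigl(1-\varepsilon+\dots+(-\varepsilon)^r\bigr)(1+\varepsilon)=1+(-1)^r\varepsilon^{r+1}\pmod m.
\]
By Newton's identities, the power sums $s_j$ of the Chern roots of $\kappa'$ satisfy
\begin{equation}\label{newton}
s_1\equiv\dots\equiv s_r\equiv0,\qquad s_{r+1}\equiv(r+1)\varepsilon^{r+1}=-(r+1)\pmod m.
\end{equation}

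\smallskip\noindent\emph{Step 4: integrality.}
The group $K_0(V)$ is generated by line bundles, since $V$ is a projective bundle over a projective space. Write $\kappa'=\sum n_i[\mathscr L_i]$ with $c_1(\mathscr L_i)=a_i\ell+b_i\varepsilon$. Then $s_j=\sum n_i(a_i^j\ell^j+b_i^j\varepsilon^j)$, and \eqref{newton} gives, modulo $m$,
\[
\sum n_ia_i^j\equiv\sum n_ib_i^j\equiv0\quad(1\le j\le r),\qquad
\sum n_i(a_i^{r+1}-b_i^{r+1})\equiv-(r+1).
\]
The polynomial $Q(u)=u(u-1)\cdots(u-r)$ is monic of degree $r+1$, and all its values at integers are divisible by $m=(r+1)!$. Consequently
\[
0\equiv\sum n_i\bigl(Q(a_i)-Q(b_i)\bigr)\equiv-(r+1)\pmod{(r+1)!}.
\]
This is false for $r\ge2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Condition (3) implies (1) by Proposition~\ref{prop:stably}, the remark following it, and Theorem~\ref{thm:free}. Condition (1) implies (2) by Deligne's theorem.

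Let $2\le r\le n-2$. Pull the connection \eqref{example} back from $\C^{r+2}$ to $\C^n$ by a coordinate projection. It is regular, and its monodromy $\rho$ is finite and irreducible by Lemma~\ref{lem:irr}. It is not free, since a basis would restrict to a basis on $\C^{r+2}$, contrary to Proposition~\ref{prop:nonfree}. By \secref{sec:rh}, no regular system with poles on $\Sg$ has the monodromy $\rho$. So (2) fails.\qed

\subsection{Scalar equations and the global problem}
In one variable, a scalar equation is turned into a system by taking derivatives of the unknown function as new unknowns. The example shows that in several variables this may be impossible without apparent singularities, even if arbitrary differential operators are allowed.

\begin{Cor}
For $2\le r\le n-2$ there are a hypersurface $\Sg$ and linearly independent algebraic functions $u_1,\dots,u_r$, holomorphic and multivalued on $B\ssm\Sg$, whose span is invariant under monodromy and which have the following property. For any linear differential operators $H_1,\dots,H_r$ with coefficients in $\A$, the Wronskian $\det\|H_iu_j\|$ has zeros outside $\Sg$ arbitrarily close to the origin.
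\end{Cor}

\begin{proof}
Let the $u_j$ be the zeroth coordinates of the vectors of a horizontal frame of \eqref{example}. They are independent because $\rho$ is irreducible. If the Wronskian had no such zeros, then $X=\|H_iu_j\|$ would be a fundamental solution of a regular system with poles only on $\Sg$ and with the monodromy $\rho$.
\end{proof}

\begin{Cor}\label{cor:global}
The following statement holds if and only if $r=1$ or $r\ge n-1$. For every algebraic hypersurface $\Sg\subset\C^n$, every $r$-dimensional representation of $\pi_1(\C^n\ssm\Sg)$ is the monodromy of a rational Pfaffian system which is holomorphic on $\C^n\ssm\Sg$ and regular, including at infinity.
\end{Cor}

\begin{proof}
Necessity follows from the example \eqref{example}. Conversely, by \cite{Del} the representation comes from a regular connection on an algebraic vector bundle over $\C^n\ssm\Sg$. This bundle is stably trivial by Hilbert's syzygy theorem, which settles $r=1$. On a smooth complex affine variety of dimension $n$, a stably trivial bundle of rank $r$ is trivial if $r>n$ \cite{Bass}, if $r=n$ \cite{Sus77}, and if $r=n-1\ge2$ \cite{FRS}.
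\end{proof}

\begin{Rem}
The obstruction in Proposition~\ref{prop:nonfree} is not topological. The Stein manifold $B\ssm\Sg$ has the homotopy type of a complex of dimension at most $r+2\le2r$. A stably trivial bundle of rank $r$ on it is topologically trivial, and so holomorphically trivial by the Oka--Grauert principle. Thus $\rho$ is the monodromy of a holomorphic system on $B\ssm\Sg$, but never of one which is meromorphic and regular along $\Sg$.
\end{Rem}

\begin{Rem}
The connection \eqref{example} has a Pfaffian form near every point of $\C^{r+2}$ except the origin. This is clear where $x\ne0$. Near a point of the $t$-axis with $t\ne0$, the variables $\tilde x$ of Lemma~\ref{lem:phi} reduce the number of variables to $r+1$, and Theorem~\ref{thm:free} applies.
\end{Rem}

\section{Adding trivial equations}

One trivial equation suffices for the example \eqref{example}, since $M\oplus\A\simeq\A^{r+1}$. In general $M\oplus\A^{n-1-r}$ is free by Theorem~\ref{thm:free}, which is the first assertion of Theorem~\ref{thm:stab}. We now prove the second one. Here the obstruction is topological.

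\subsection{A universal example}
Fix a prime $p$. Consider the linear space of all collections $(x,y,C,\Phi)$, where $x$, $y$, $C$ are complex matrices of sizes $(p-1)\times(p+1)$, $(p+1)\times(p-1)$ and $(p+1)\times(p+1)$, and $\Phi$ is a form of degree $p$ on $\C^{p+1}$. Where $\det xy\ne0$, put
\[
W=\Ker x,\qquad \Theta=\bigl(1-y(xy)^{-1}x\bigr)C\big|_W.
\]
Then $W$ is a bundle of rank $2$ and $\Theta$ is its endomorphism.

Let $U$ be the set where $\det xy\ne0$, the eigenvalues of $\Theta$ are distinct, and $\Phi$ vanishes on no eigenvector. Each of these conditions removes a divisor and is invariant under scaling. So $U$ is the complement of a homogeneous hypersurface. It contains the point
\[
x^0=(0\,|\,1_{p-1}),\quad y^0=(x^0)^{\mathsf T},\quad C^0=\diag(1,-1,0,\dots,0),\quad \Phi^0=\xi_1^p+\xi_2^p.
\]

Let $v\colon U\to\C^{p+1}\ssm\{0\}$ be the last row of $x$. The other $p-2$ rows identify $\Ker v/W$ with a trivial bundle, and $y$ splits this quotient. Thus
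\begin{equation}\label{kerv}
\Ker v\simeq W\oplus\C^{p-2}.
\end{equation}

We use cohomology with coefficients in $\Fp$. Let $\theta\in H^{2p+1}(U)$ be the pullback by $v$ of a generator of $H^{2p+1}(\C^{p+1}\ssm\{0\})$. Let $\mathcal P^1$ be the first Steenrod power, or $\operatorname{Sq}^2$ if $p=2$.

\begin{Lem}\label{lem:steenrod}
The class $\theta$ does not belong to $\mathcal P^1H^3(U)$.
\end{Lem}

\begin{proof}
The group $\SU(p+1)$ acts on $U$ by linear changes of coordinates in $\C^{p+1}$. Let $j\colon\SU(p+1)\to U$ be the orbit map of the point above. The composition $v\circ j$ sends a matrix to the last row of its inverse. This is the standard fibration over $S^{2p+1}$, so $j^*\theta\ne0$.

The chosen point is fixed by the cyclic subgroup $\varGamma\subset\SU(2)\subset\SU(p+1)$ of matrices $\diag(\zeta,\zeta^{-1},1,\dots,1)$ with $\zeta^p=1$. So the restriction of $j$ to $\SU(2)$ factors through the covering $\SU(2)\to\SU(2)/\varGamma$. This covering has degree $p$ and induces zero on $H^3$. The restriction $H^3(\SU(p+1))\to H^3(\SU(2))$ is an isomorphism, hence $j^*H^3(U)=0$. It follows that $j^*$ annihilates $\mathcal P^1H^3(U)$, while it does not annihilate $\theta$.
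\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}
Let $n=2p+2$, and let $U'$ be the intersection of $U$ with a generic linear subspace $\C^n$. We use the Zariski--Lefschetz theorem \cite{HL,GM}: \emph{the complement of a projective hypersurface and its section by a generic $\P^{n-1}$ form an $(n-1)$-connected pair}. The same then holds for the $\C^*$-bundles $U$ and $U'$ over these complements. Hence the restriction $H^i(U)\to H^i(U')$ is bijective for $i=3$ and injective for $i=2p+1$. By Lemma~\ref{lem:steenrod},
\begin{equation}\label{notin}
\theta|_{U'}\notin\mathcal P^1H^3(U').
\end{equation}

Lemma~\ref{lem:eigen} turns $W|_{U'}$ into a regular connection $M$ of rank $2$ on $(\C^n,0)$ with finite monodromy. Suppose that $M\oplus\A^{p-2}$ is free. By \eqref{kerv}, the bundle $\Ker v$ is then trivial over $U'\cap B$. The inclusion of this set into the cone $U'$ is a homotopy equivalence, so $\Ker v$ is topologically trivial over $U'$. Therefore $v|_{U'}$ is the last row of a continuous map $U'\to\GL(p+1,\C)$.

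By the computation of Borel and Serre \cite{BoS}, the class that the last row pulls back to $H^{2p+1}(\GL(p+1,\C))$ is $\mathcal P^1$ of a class of degree $3$. This contradicts \eqref{notin}.\qed

\subsection{Concluding remarks}
For $n=2p+2$, the largest number of trivial equations needed by a connection of rank $2$ lies between $p-1$ and $2p-1$. We do not know its exact value.

Theorem~\ref{thm:main} concerns all polar hypersurfaces at once, and its positive part gives no control over the order of the poles. It would be interesting to describe the hypersurfaces for which the local Riemann--Hilbert problem is solvable in every rank.

\end{document}
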